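\documentclass{article}
\usepackage{amsmath,amsthm,amssymb,palatino,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\Jac}{\mathrm{Jac}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\uu}{\mathbf{u}}
\newcommand{\LL}{\overline{\mathcal{L}}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}

\title{Counting points at Mumford's angle.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In $1965$ Mumford noticed that two points of large and nearly equal height on a curve of genus $g\geq 2$ make an angle of at least about $\arccos(1/g)$ in the Mordell-Weil lattice. A quarter of a century later Vojta treated points of very different heights, but only at the angle $\arccos(1/\sqrt{g})$. It is Vojta's angle that has governed uniform bounds on the number of points.

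We show that one may count at Mumford's angle after all. Every curve $C$ of genus $g\geq 2$ over a number field $K$ satisfies
$$\#C(K)\leq g^{O(1)}\cdot\left(1+\frac{2\log g}{g^2}\right)^{\rank\Jac(C)(K)},$$
and for $S$-integral solutions of $y^2=f(x)$ the base drops further: when $\deg f=5$ it is less than $1.09$.

This improves the base $2$ of Alp\"oge and the base $\min(1+\frac{5}{4\sqrt g},1+\frac{3\log g}{g})$ of Yu-Yuan-Zhou. The new ingredient is that a group of rank $r$ contains only $O(r)$ points of the curve whose heights are large and widely spaced.
\end{abstract}

\section{Introduction.}

Fix a number field $K$, a finite set $S$ of its places, and a monic $f\in\oo_{K,S}[t]$ of degree $d\geq5$ whose discriminant $\Delta_f$ is an $S$-unit. Write $C_f$ for the smooth projective model of $y^2=f(x)$, and put
$$g:=\left\lfloor\tfrac{d-1}{2}\right\rfloor,\quad r:=\rank\Jac(C_f)(K),\quad s:=[K:\Q]+\#S,\quad K_f:=K[t]/(f).$$
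By streamlining Siegel's descent, Alp\"oge \cite{alpoge} bounded the number of $S$-integral solutions of $y^2=f(x)$ by $2^r\cdot O(1)^{d^3s}$, and also by $\#\Cl(\oo_{K_f,S})[2]\cdot O(1)^{d^3s}$.\footnote{For earlier bounds see \cite{evertse-silverman} and \cite[Theorem 5.3.5]{bombieri-gubler}. In his second bound Alp\"oge may replace $f$ by any factor of degree at least $3$. We only consider $f$ itself.} The first bound has since been overtaken by a bound on all rational points. Making explicit the theorem of Dimitrov-Gao-Habegger \cite{dgh} and K\"uhne \cite{kuhne}, Yu-Yuan-Zhou \cite{yyz} prove that every curve of genus $g\geq 2$ and Mordell-Weil rank $r$ has at most
\begin{equation}\label{yyz}
10^{13}g^8\cdot\min\left(1+\frac{5}{4\sqrt g},\,1+\frac{3\log g}{g}\right)^r
\end{equation}
rational points. This base is $1+g^{-1+o(1)}$. Mumford's gap principle \cite{mumford} suggests $1+g^{-2+o(1)}$, and that is what we prove.

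For an integer $n\geq2$ let
$$\rho_n:=\frac12\left(\frac{n}{\sqrt{n^2-1}}-1\right),\qquad b(n):=(1+\rho_n)^{1+\rho_n}\rho_n^{-\rho_n}.$$
This is the base in the Kabatiansky-Levenshtein bound \cite{kl} for spherical codes with inner products at most $1/n$. We have $b(2)=1.320\ldots$, $b(4)=1.087\ldots$, and $\log b(n)\sim\frac{\log n}{2n^2}$. Implied constants are absolute unless a subscript says otherwise.

\begin{thm}\label{integral}
With $K,S,f$ as above and $0<\eps\leq1$,
$$\#\{(x,y)\in\oo_{K,S}^2:y^2=f(x)\}\leq d^{O_\eps(1)}\cdot O_\eps(1)^{s}\cdot b(2g)^{(1+\eps)r}.$$
Moreover, with $\theta:=\log_2\left(1+\frac{2\log g}{g^2}\right)<0.43$,
$$\#C_f(K)\leq d^{O(1+s/d)}\cdot\left(\#\Cl(\oo_{K,S})[2]\cdot\#\Cl(\oo_{K_f,S})[2]\right)^{\theta}.$$
\end{thm}

For example, let $f\in\Z[t]$ be monic and squarefree of degree $d\geq 5$. The second statement and the classical bound on class numbers give $\#C_f(\Q)\ll_d|\Delta_f|^{(\log_2g)/g^2}$.

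Integrality is used only to pass from $b(g)$ to $b(2g)$. Let $C/\Qbar$ be any smooth projective curve of genus $g\geq2$, with Jacobian $J$ and canonical class $\omega$. We view $P\in C(\Qbar)$ as the vector $P-\frac{\omega}{2g-2}\in J(\Qbar)\otimes\R$.

\begin{thm}\label{rational}
If $X\subseteq C(\Qbar)$ spans a space of dimension at most $r$ and $0<\eps\leq 1$, then $\#X\leq g^{O_\eps(1)}\cdot b(g)^{(1+\eps)r}$. In particular, if $C$ is defined over a number field $K$, then
$$\#C(K)\leq g^{O(1)}\cdot\left(1+\frac{2\log g}{g^2}\right)^{\rank J(K)}.$$
\end{thm}

The base is smaller than that of \eqref{yyz} in every genus, though we make no attempt to match the factor $10^{13}g^8$. The number of points is thus polynomial in $g$ as long as $r\ll g^2$, where \eqref{yyz} needs $r\ll g$.

Both theorems rest on the following one. Write $|\cdot|^2$ for the N\'eron-Tate height and $\Omega>0$ for the self-intersection of Zhang's admissible canonical bundle, normalized as in Section \ref{green}.

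\begin{thm}\label{scales}
There is an absolute constant $c$ with the following property. Suppose that $P_1,\ldots,P_n\in C(\Qbar)$ span a space of dimension at most $r$, where $r\geq1$, and that
$$|P_1|^2\geq g^{cr}\,\Omega,\qquad |P_{i+1}|^2\geq g^{cr}\,|P_i|^2\quad(1\leq i<n).$$
Then $n<150r$.
\end{thm}

This is sharp up to the constant $150$, since $n=r$ is always possible. The usual argument, which applies Vojta's inequality \cite{vojta} to one pair of points at a time, bounds $n$ exponentially in $r$.

Here is the idea. Among $150r$ vectors in $\R^r$ no two need be at a small angle, but there are many linear relations, and we use them all at once. They yield $m$ of the points and an $m\times m$ matrix $0\leq B\leq1$ with small diagonal for which
$$\frac9{10}\sum_ia_i^2|P_i|^2-\sum_{i,j}B_{ij}a_ia_j\langle P_i,P_j\rangle<0,\qquad a_i\approx\frac{1}{|P_i|}.$$
The left side is the height of $(P_1,\ldots,P_m)$ with respect to a line bundle on $C^m$. Replace $\frac9{10}$ by a variable. The top self-intersection of this bundle then turns out to be a mixed characteristic polynomial in the sense of Marcus-Spielman-Srivastava \cite{mss}, and their solution of the Kadison-Singer problem places its roots below $\frac56$. It follows that our bundle is ample, and this rules out so negative a height.

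What remains is to count points of nearly equal height. For points of small height Mumford's inequality holds only up to a positive semidefinite matrix, and we check that the Kabatiansky-Levenshtein argument tolerates such an error. Integral points are moreover close to infinity, hence to each other, at the places of $S$. This halves the cosine.

Finally, we do not obtain a bound subexponential in $r$. By Theorem \ref{scales} the remaining exponential loss comes entirely from points of nearly equal height. There the gap principle alone can save at most the factor $\log g$ in our exponent, because $\R^r$ contains $e^{c'r/g^2}$ unit vectors with pairwise inner products at most $\frac1{2g}$, for an absolute $c'>0$.\footnote{The Kabatiansky-Levenshtein bound has recently been sharpened, see \cite{salmon} and the references there. We have not tried to use this.}

\section{Acknowledgments.}

The closest earlier work is \cite{yyz}. We take from it the admissible setting and a lower bound for the archimedean $\varphi$-invariant. The use of the arithmetic Siu inequality in Vojta's method is due to Yuan \cite{yuan-vojta}. Working on a high power of the variety and proving ampleness by a product theorem is Faltings' idea \cite{faltings}, and our use of successive minima follows Faltings-W\"ustholz \cite{fw}. That many linear relations should bound a height is the principle behind Habegger's theorem \cite{habegger}. Smoothing Green's functions to get positivity goes back to Faltings and Elkies, and is used to count small points in \cite{lsw,yyz}. Sorting integral points by their local heights and then packing spheres is the method of Silverman, Helfgott, and Helfgott-Venkatesh \cite{hv}. See \cite{alpoge-genus-two} for sphere packing in genus two.

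\section{Green's functions.}\label{green}

We first recall Zhang's theory \cite{zhang-admissible,zhang-small}. In this section and the next, $K$ is a number field so large that $C$ has split semistable reduction, there is a line bundle $\alpha$ with $(2g-2)\alpha=\omega$, and the finitely many points under discussion are rational. Absolute values extend the usual ones on $\Q$, and $w_v:=[K_v:\Q_v]/[K:\Q]$. Arithmetic intersection numbers are divided by $[K:\Q]$, so that they do not depend on $K$.

At an archimedean $v$, let $\omega_1,\ldots,\omega_g$ be orthonormal holomorphic differentials and let $\mu:=\frac{\sqrt{-1}}{2g}\sum_k\omega_k\wedge\bar\omega_k$, a probability measure. Normalize $dd^c$ by $dd^c\log|z|=\delta_0$. The Green's function $G_v$ satisfies $dd^cG_v(P,\cdot)=\mu-\delta_P$ and $\int G_v(P,\cdot)\,d\mu=0$.

At a finite $v$, let $\Gamma_v$ be the reduction graph of the minimal regular model, with edges of length $-\log|\varpi_v|_v$ for a uniformizer $\varpi_v$. It carries Zhang's probability measure $\mu$, with Green's function $g_\mu$. A point $P$ specializes to a vertex $\tilde P$, and its residue disc $D_P$ is an open unit disc, with a coordinate $z$ vanishing at $P$. Then
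$$G_v(P,Q)=g_\mu(\tilde P,\tilde Q)+i_v(P,Q),$$
where $i_v(P,Q):=-\log|z(Q)|_v$ if $Q\in D_P$, and $i_v(P,Q):=0$ otherwise.

At every place the admissible metric on $\omega$ is given by
$$\log\|dz\|_v(P)=\lim_{Q\to P}\left(G_v(P,Q)+\log|z(Q)|_v\right).$$
Put $\Omega:=\bar\omega^2$, $\beta:=\frac{\Omega}{4g(g-1)}$, and $\bar\alpha:=\frac{\bar\omega}{2g-2}$. Let $\bar\Theta$ be the line bundle on $J$ given by the sum of a theta divisor and its image under $[-1]$, with its canonical adelic metric. It is nef, and $|\cdot|^2$ is its height. The Hodge index theorem says that $\langle P,Q\rangle=-(\bar P-\bar\alpha)\cdot(\bar Q-\bar\alpha)$, and adjunction says that $\bar P^2=-\bar P\cdot\bar\omega$. Expanding, we get
\begin{align}
h_{\bar\omega}(P)&=\left(1-\tfrac1g\right)|P|^2+\beta,\label{adjunction}\\
\langle P,Q\rangle+\sum_vw_vG_v(P,Q)&=\frac{|P|^2+|Q|^2}{2g}-\beta\qquad(P\neq Q).\label{mumford}
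\end{align}
The pullback $\bar\Theta_C$ of $\bar\Theta$ under $P\mapsto P-\alpha$ is $2g\bar\alpha$ shifted by the constant $-\bar\alpha^2$. Hence
\begin{equation}\label{theta}
\deg\Theta_C=2g,\qquad\bar\Theta_C^2=\tfrac{g}{g-1}\,\Omega.
\end{equation}
By Zhang's theorem on successive minima, the essential minimum of $\bar\Theta_C$ is at most $\bar\Theta_C^2/\deg\Theta_C\leq\Omega/2$.

For finite $v$ let $T_v$ be the total length of $\Gamma_v$. For archimedean $v$ let $\ell_v$ be the minimum of $1$ and the hyperbolic systole of $C_v$, and let $T_v:=c_0g/\ell_v$, with $c_0$ a large absolute constant. We need three facts about Zhang's invariants $\varphi_v$. First, $\Omega\geq\frac{g-1}{2g+1}\sum_vw_v\varphi_v$, by Zhang, de Jong, and Wilms (see \cite[\S1]{yyz}). Second, $\varphi_v\geq\frac{3}{88}T_v$ for finite $v$, by Cinkir \cite{cinkir}. Third, $\varphi_v\geq10^{-7}g^{-5/3}/\ell_v$ for archimedean $v$, by Yu-Yuan-Zhou \cite[\S1]{yyz}. Together they give
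\begin{equation}\label{T}
1\leq T:=\sum_vw_vT_v\ll g^3\,\Omega.
\end{equation}

We also need discs at an archimedean $v$. Let $R(P)$ be the minimum of $1$ and the hyperbolic injectivity radius at $P$. This is a $1$-Lipschitz function. Let $D_P$ be the ball $B(P,R(P))$, and let $z$ map it conformally onto the unit disc, with $z(P)=0$. The Bergman kernel of $C_v$ is at most that of $D_P$. In other words,
\begin{equation}\label{bergman}
g\mu\leq dd^c\psi\ \text{ on }D_P,\qquad\text{where }\psi(z):=-\tfrac12\log(1-|z|^2).
\end{equation}

\begin{lem}\label{discs}
At every place, $\log\|dz\|_v(P)\leq T_v$ and $G_v\geq-T_v$.
\end{lem}

\begin{proof}
Write $[\cdot,\cdot]$ for the Dirichlet form: $[u,u]$ is $\frac1{2\pi}\int|\nabla u|^2$ on a Riemann surface and $\int|u'|^2$ on a graph. If $\nu$ is a probability measure of finite energy, then its potential $u_\nu$ with respect to the Green's function satisfies
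\begin{equation}\label{dual}
[u_\nu,u]=\nu(u)-\mu(u)
\end{equation}
for all $u$ of finite energy.

Let $v$ be finite. By Cauchy-Schwarz, $|u(x)-\mu(u)|^2\leq T_v\cdot[u,u]$ for $x\in\Gamma_v$. So $g_\mu(x,x)\leq T_v$ by \eqref{dual}, and hence $|g_\mu(x,y)|\leq T_v$. Both claims follow.

Let $v$ be archimedean. For $0<\rho\leq\frac12$ let $\nu_{P,\rho}$ be the uniform measure on the circle $|z|=\rho$ in $D_P$, and let $u_{P,\rho}$ be its potential. By \eqref{bergman} the functions $G_v(Q,\cdot)-\psi$ and $G_v(P,\cdot)+\log|z|-\psi$ are superharmonic on $D_P$. Since $\psi(\rho)\leq\rho^2$, two applications of the mean value inequality give
\begin{equation}\label{mean}
\begin{aligned}
{[u_{P,\rho},u_{Q,\rho}]}&\leq G_v(P,Q)+2\rho^2\qquad(P\neq Q),\\
[u_{P,\rho},u_{P,\rho}]&\leq\log\|dz\|_v(P)+\log(1/\rho)+2\rho^2.
\end{aligned}
\end{equation}
On the other hand $G_v(Q,Q')+\log|z(Q)-z(Q')|$ is subharmonic in each variable on $D_P^2$, so $\log\|dz\|_v(P)\leq[u_{P,1/2},u_{P,1/2}]$. By this, \eqref{mean}, and Cauchy-Schwarz, both claims reduce to the bound $[u_{P,1/2},u_{P,1/2}]\ll g/\ell_v$. By \eqref{dual} it suffices to prove that, for smooth $u$,
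\begin{equation}\label{poincare}
|\nu_{P,1/2}(u)-\mu(u)|^2\ll(g/\ell_v)\cdot[u,u].
\end{equation}

We use the collar theorem \cite[\S4.1]{buser}. Outside at most $3g-3$ collars we have $R\gg1$. In the collar about a geodesic of length $l$, at distance $t$ from that geodesic, the area element is $l\cosh t\,dt\,d\vartheta$ with $\vartheta\in\R/\Z$, and $R\gg\min(1,l\cosh t)$. The total area is $4\pi(g-1)$. Therefore $\int R^{-2}\,d\mathrm{area}\ll g/\ell_v$.

Choose a maximal family of disjoint balls $B(Q_j,R(Q_j)/100)$. By the last estimate there are $O(g/\ell_v)$ of them. As $R$ is $1$-Lipschitz, the balls $B_j:=B(Q_j,R(Q_j)/10)$ cover $C_v$, the dilates $5B_j$ have bounded overlap, and $B_k\subseteq5B_j$ whenever $B_k$ meets $B_j$. Let $m_j$ be the mean of $u$ on $B_j$ with respect to area, and let $E_j:=\int_{5B_j}|\nabla u|^2$.

The Poincar\'e inequality on a disc gives $|m_j-m_k|^2\ll E_j$ when $B_k$ meets $B_j$. Join any two of the balls by a chain without repetitions and apply Cauchy-Schwarz. This gives $|m_j-m_k|^2\ll(g/\ell_v)[u,u]$ for all $j,k$. By \eqref{bergman} and the Poincar\'e inequality we also have $\int_{B_j}|u-m_j|^2d\mu\ll E_j$. Hence $|\mu(u)-m_j|^2\ll(g/\ell_v)[u,u]$ for every $j$. Finally, if $P\in B_j$, then $B_j\subseteq D_P$ has radius $\gg R(P)$, and the trace inequality on $D_P$ gives $|\nu_{P,1/2}(u)-m_j|^2\ll[u,u]$. This proves \eqref{poincare}.
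\end{proof}

The next lemma is our form of the gap principle. It has no hypothesis on the heights.

\begin{lem}\label{gap}
Let $X\subseteq C(K)$ be finite, $Z\in C(K)-X$, and $0<\delta\leq\frac12$. Let $t_v\geq0$ be numbers, almost all zero, such that $G_v(P,Z)\geq t_v$ for all $P\in X$ whenever $t_v>0$. Then there is a positive semidefinite matrix $(M_{PQ})_{P,Q\in X}$, with $M_{PP}\ll_\delta g^4\Omega$, such that for $P\neq Q$
$$\langle P,Q\rangle+M_{PQ}\leq\frac{|P|^2+|Q|^2}{2g}-(1-\delta)\beta-\sum_vw_vt_v.$$
\end{lem}

When all $t_v$ vanish, $Z$ plays no role.

\begin{proof}
Let $0<\eta\leq\frac12$. Fix $v$ and write $t:=t_v$. We construct functions $u_P$ (for $P\in X$) and $u$ such that
\begin{align*}
[u_P,u_Q]&\leq G_v(P,Q)+O(\eta)\quad(P\neq Q),&[u,u]&\geq t,\\
[u_P,u_P]&\leq2T_v+t+O(\log(1/\eta)),&[u_P,u]&\geq[u,u]-O(\eta),
\end{align*}
with no error terms when $v$ is finite. If $t=0$ we take $u=0$.

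Let $v$ be archimedean. Take $u_P:=u_{P,\rho}$ with $\rho:=\eta e^{-t-T_v}$. The two inequalities on the left follow from \eqref{mean} and Lemma \ref{discs}. If $t>0$, take $u:=\min(G_v(Z,\cdot),t)$. Then $\mu(u)\leq0$, and $|\nabla u|^2=\nabla u\cdot\nabla G_v(Z,\cdot)$ almost everywhere. So $[u,u]=t-\mu(u)\geq t$.

By \eqref{bergman}, on the part $|z|<\frac34$ of $D_P$ we may write $\mu=dd^c\chi$ with $|\chi|+|\nabla\chi|\ll1$ in the coordinate $z$. There $e^{-G_v(Z,\cdot)}=|F|e^{-\chi}$ with $F$ holomorphic, and $|F|\ll e^{T_v}$ by Lemma \ref{discs}. So $e^{-G_v(Z,\cdot)}$ is $O(e^{T_v})$-Lipschitz on $|z|\leq\frac12$. It is at most $e^{-t}$ at $P$, and hence $u\geq t-O(\eta)$ on $|z|=\rho$. Now \eqref{dual} gives the fourth inequality.

Let $v$ be finite, and put $l:=t+T_v$. For each $P\in X\cup\{Z\}$ attach to $\Gamma_v$ at $\tilde P$ a segment of length $l$, with far end $P'$. Glue the segments of $P$ and $Q$ along an initial part of length $\min(i_v(P,Q),l)$. The Green's function $g'$ of $\mu$ on the enlarged graph satisfies
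$$g'(P',Q')=g_\mu(\tilde P,\tilde Q)+\min(i_v(P,Q),l),$$
where $i_v(P,P)=\infty$. Taking $u_P:=g'(P',\cdot)$ gives the inequalities on the left. If $t>0$, take $u:=\min(g'(Z',\cdot),t)$. Since $g_\mu\geq-T_v$, we have $u(Z')=u(P')=t$ for all $P\in X$. So, as before, $[u_P,u]=[u,u]=t-\mu(u)\geq t$.

In both cases the Gram matrix $M^v_{PQ}:=[u_P-u,u_Q-u]$ satisfies $M^v_{PQ}\leq[u_P,u_Q]-t+O(\eta)$, again with no error when $v$ is finite. It vanishes for almost all $v$. Put $M:=\sum_vw_vM^v$. By \eqref{T} we have $\beta\gg g^{-5}$, so taking $\eta$ to be a small multiple of $\delta g^{-5}$ makes the total error at most $\delta\beta$. The inequality now follows from \eqref{mumford}, and $M_{PP}\leq2T+O(\log(g/\delta))\ll_\delta g^4\Omega$.
\end{proof}

\section{Proof of Theorem \ref{scales}.}

Suppose for a contradiction that $n=150r$. Inequalities between symmetric matrices are meant in the sense of quadratic forms.

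\subsection*{The matrix.}

For $I\subseteq\{1,\ldots,n\}$ let $U_I$ be the Gram matrix of the unit vectors $P_i/|P_i|$, $i\in I$. Choose $I$ minimizing $(24/25)^{\#I}\det(1+U_I)$. The empty set gives the value $1$. The Gram matrix of the full set has trace $150r$ and rank at most $r$, so the full set gives at most $((24/25)^{150}\cdot151)^r<1$. Hence $I\neq\emptyset$. Discard the other points and renumber, so that $I=\{1,\ldots,m\}$ with $m\leq150r$. The hypotheses on the heights still hold.

Put $U:=U_I$ and $B:=1-(1+U)^{-1}$. By minimality and Cramer's rule, the diagonal entries of $(1+U)^{-1}$ are at least $\frac{24}{25}$. Thus
\begin{equation}\label{B}
0\leq B\leq1,\qquad B_{ii}\leq\tfrac1{25}.
\end{equation}
Also $BU=U-B$, so $\tr(BU)\geq\frac{24}{25}m$. Moving $B$ slightly towards the scalar matrix $\frac1{50}$ makes the inequalities \eqref{B} strict. We may therefore replace $B$ by a rational symmetric matrix satisfying \eqref{B} and $\tr(BU)>\frac{19}{20}m$. Now choose positive rationals $a_i\leq1/|P_i|$ very close to $1/|P_i|$. Then
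\begin{equation}\label{negative}
\frac9{10}\sum_ia_i^2|P_i|^2-\sum_{i,j}B_{ij}a_ia_j\langle P_i,P_j\rangle\leq-\frac m{20},
\end{equation}
and, if $c$ is large,
\begin{equation}\label{spacing}
a_i^2/a_{i+1}^2\geq1000\,m^4(g+1)^m\qquad(1\leq i<m).
\end{equation}

\subsection*{The line bundle.}

For $\mathbf n\in\Z^m$ let $\iota_{\mathbf n}:C^m\to J$ be the map $(Q_i)\mapsto\sum n_i(Q_i-\alpha)$. By the theorem of the cube, $\iota_{\mathbf n}^*\bar\Theta$ is quadratic in $\mathbf n$. So there is a linear map $A\mapsto\LL(A)$, from rational symmetric matrices to adelic $\Q$-line bundles on $C^m$, with $\LL(\mathbf n\mathbf n^t)=\iota_{\mathbf n}^*\bar\Theta$. The height of $\LL(A)$ is $\sum A_{ij}\langle Q_i,Q_j\rangle$. If $A\geq0$ then $\LL(A)$ is nef, since $A$ is then a nonnegative rational combination of matrices $\mathbf n\mathbf n^t$. With $D:=\mathrm{diag}(a_i)$ and $\lambda\in\Q$, put
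$$\bar N:=\LL(D^2)=\sum_ia_i^2\,\pr_i^*\bar\Theta_C,\qquad\bar L_\lambda:=\lambda\bar N-\LL(DBD).$$
We drop the bars when we forget the metrics.

We compute $L_\lambda^m$ at an archimedean place. Let $\xi(Q)\in\mathbb C^g$ be a unit vector proportional to $(\omega_k(Q))_k$. Let $\xi_i:=\xi(Q_i)$, where the $Q_i$ are independent random points with law $\mu$. By orthonormality $\E\,\xi_i\xi_i^*$ is the scalar matrix $1/g$. The curvature of $\LL(A)$ is $\sqrt{-1}\sum_{i,j,k}A_{ij}\,\pr_i^*\omega_k\wedge\pr_j^*\bar\omega_k$. Integrating its top power gives
\begin{equation}\label{volume}
L_\lambda^m=m!\cdot\prod_i(2ga_i^2)\cdot p(\lambda),\qquad p(\lambda):=\E\det\left(\lambda\delta_{ij}-B_{ij}\,\xi_j^*\xi_i\right).
\end{equation}

\begin{lem}\label{roots}
If $B$ satisfies \eqref{B}, then all roots of $p$ are real and less than $\frac56$.
\end{lem}

\begin{proof}
Let $v_i$ be independent bounded random vectors, and put $A_i:=\E\,v_iv_i^*$. The expected characteristic polynomial of $\sum v_iv_i^*$ depends only on the $A_i$, and is affine in each of them. Marcus-Spielman-Srivastava prove that it is real-rooted, and that its roots are at most $(1+\sqrt\eta)^2$ if $\sum A_i=1$ and $\tr A_i\leq\eta$ for all $i$ \cite[Theorem 4.1, Corollary 4.4, Theorem 5.1]{mss}.

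As is well known, the hypothesis $\sum A_i\leq1$ suffices. Indeed, we can complete the sum to $1$ by adjoining nonzero positive semidefinite matrices of small trace, so it is enough to see that adjoining such a matrix $A'$ cannot lower the largest root. Let $q_t$ be the polynomial obtained by adjoining $tA'$, and let $x_t$ be its largest root. Then $x_t$ is continuous for $t\geq0$, and it tends to infinity because the sum of the roots does. If $x_1<x_0$, then $x_t=x_0$ for some $t>1$. The affine function $t\mapsto q_t(x_0)$ then vanishes identically, which contradicts $x_1<x_0$.

Now write $B_{ij}=y_i\cdot y_j$ with $y_i\in\R^m$, so that $\sum y_iy_i^t\leq1$ and $|y_i|^2\leq\frac1{25}$. The matrix $(B_{ij}\xi_j^*\xi_i)$ is the Gram matrix of the vectors $v_i:=y_i\otimes\xi_i$. So $\lambda^{mg-m}p(\lambda)$ is the expected characteristic polynomial of $\sum v_iv_i^*$. Applying the above to $\sqrt g\,v_i$ with $\eta=g/25$, we find that its roots are at most $(g^{-1/2}+\frac15)^2<\frac56$.
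\end{proof}

Let $\sigma\neq0$ be a section of $kL_\lambda$. Expand it at a point of $C^m$, using a local frame and local coordinates $z_i$ on the factors. Its \emph{index} at that point is the least value of $\sum e_i/(ka_i^2)$ over the monomials $z^e$ that occur. Wherever the index is at least $\sum e_i/(ka_i^2)$, the coefficient of $z^e$ is a well-defined element $\partial^e\sigma$ of the fibre of $kL_\lambda+\sum e_i\,\pr_i^*\omega$.

We will use the following consequence of Evertse's version of Roth's lemma \cite[Theorem 3]{evertse}. Let $m\geq2$ and $0<\eta\leq1$. Let $F\neq0$ be a form over $\Qbar$ on $(\mathbb P^1)^m$ of multidegree $(d_i)$, with $d_i/d_{i+1}\geq2m^3/\eta$. Then, for the weights $\sum e_i/d_i$, the form $F$ has index less than $\eta$ at every algebraic point all of whose coordinates have sufficiently large height in terms of $F$ and $\eta$.

\begin{lem}\label{nef}
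If \eqref{B} and \eqref{spacing} hold, then $L_{17/20}$ is nef on $C^m_{\Qbar}$.
\end{lem}

\begin{proof}
We induct on $m$, the case $m=1$ being clear. On a fibre of $\pr_i$ the bundle $L_\lambda$ is numerically the bundle built from $B$ and $D$ with the $i$-th row and column deleted, and these again satisfy \eqref{B} and \eqref{spacing}. So, for $\lambda\geq\frac{17}{20}$, the bundle $L_\lambda$ has nonnegative degree on every curve inside such a fibre.

The bundle $L_1$ is nef because $B\leq1$. We descend from $1$ to $\frac{17}{20}$ in $30m$ steps of size $\gamma:=\frac1{200m}$. So let $\lambda\in[\frac{17}{20}+\gamma,1]$ be rational with $L_\lambda$ nef, and let $Y\subseteq C^m$ be an irreducible curve dominating every factor. We must show that $L_{\lambda-\gamma}\cdot Y\geq0$.

By Lemma \ref{roots} we have $p(\lambda)>0$ and $p'(\lambda)/p(\lambda)\leq60m$. By \eqref{volume} this gives $L_\lambda^m>m\,L_\lambda^{m-1}\cdot(2\gamma N)$. So $L_{\lambda'}$ is big for $\lambda':=\lambda-2\gamma$, by Siu's criterion \cite[Theorem 2.2.15]{lazarsfeld}. Let $\sigma$ be a nonzero section of some $kL_{\lambda'}$.

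We claim that $\sigma$ has index less than $\gamma$ at some point of $Y$. Choose a nonconstant map $C\to\mathbb P^1$ of degree $q\leq g+1$, and let $\pi:C^m\to(\mathbb P^1)^m$ be its $m$-th power. By the projection formula, $\pi_*\mathrm{div}(\sigma)$ is cut out by a form $F$ of multidegree
$$d_i=2gq^{m-1}ka_i^2(\lambda'-B_{ii}),\qquad\text{where }\tfrac45\leq\lambda'-B_{ii}\leq1.$$
Put $\eta:=\gamma/(2gq^{m-1})$. Then \eqref{spacing} gives $d_i/d_{i+1}\geq2m^3/\eta$. Since $Y$ dominates every factor, it has points $Q$ at which $\pi$ is \'etale and all coordinates of $\pi(Q)$ have arbitrarily large height. For such a $Q$, the form $F$ has index less than $\eta$ at $\pi(Q)$. Near $Q$ the section $\sigma$ divides $\pi^*F$, and the claim follows.

Choose $e$ attaining the least index of $\sigma$ on $Y$. Then $e_i\leq\gamma ka_i^2$, and $\partial^e\sigma$ is a nonzero regular section on $Y$ of $kL_{\lambda'}+\sum e_i\,\pr_i^*\omega$. Since $\deg\omega<\deg\Theta_C$, we conclude that $(L_{\lambda'}+\gamma N)\cdot Y\geq0$, as required.
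\end{proof}

\subsection*{A small section of small index.}

From now on $\bar L:=\bar L_{9/10}$, $P:=(P_1,\ldots,P_m)$, and $k$ is large and divisible. By Lemma \ref{nef}, $L$ is ample. Put
$$V:=H^0(C^m_K,kL),\qquad\Sigma:=\sum_ia_i^2,\qquad\Pi:=\prod_i(2gka_i^2),$$
and let $h(\sigma):=\sum_vw_v\log\sup\|\sigma\|_v$ for $0\neq\sigma\in V$. The suprema are over $C^m(\overline{K_v})$.

\begin{lem}\label{section}
Some $0\neq\sigma\in V$ has index at most $m/100$ at $P$ and satisfies $h(\sigma)\leq(m+1)(200g)^m\cdot k\Omega\Sigma$.
\end{lem}

\begin{proof}
Let $n_0:=\dim V$. Since $\frac9{10}N-L$ is nef, we have $L^m<N^m$, and so $n_0\leq\Pi$. We make three observations.

First, $h(\sigma)\geq-k\Omega\Sigma$ for every $0\neq\sigma\in V$. Indeed, infinitely many points of $C(\Qbar)$ have height at most $\Omega$. So there is a tuple $Q$ of such points with $\sigma(Q)\neq0$, and then $-h(\sigma)\leq kh_{\bar L}(Q)\leq kh_{\bar N}(Q)\leq k\Omega\Sigma$.

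Second, $V$ has a basis $\sigma_1,\ldots,\sigma_{n_0}$ with $\sum_jh(\sigma_j)\leq mk\Omega\Sigma\Pi$. To see this, let $\chi(k\bar L)$ be the logarithm of the volume of the unit ball for the supremum norm divided by the covolume of the lattice of integral sections. Yuan's theorem \cite[Theorem 2.2]{yuan} states that
$$\frac{\chi(k(\bar A_1-\bar A_2))}{[K:\Q]}\geq\frac{\bar A_1^{m+1}-(m+1)\bar A_1^m\cdot\bar A_2}{(m+1)!}\,k^{m+1}+o(k^{m+1})$$
for ample hermitian line bundles $\bar A_1,\bar A_2$ on a model of $C^m$. By uniform approximation of the metrics, it holds with an arbitrarily small loss in the leading coefficient for nef adelic bundles. Take $\bar A_1=\frac9{10}\bar N$ and $\bar A_2=\LL(DBD)$. As $\bar N-\bar A_2$ is nef, we have $\bar A_1^m\cdot\bar A_2\leq\frac9{10}\bar N^{m+1}$. Minkowski's second theorem and \eqref{theta} now give a basis with
$$\sum_jh(\sigma_j)\leq-\frac{\chi(k\bar L)}{[K:\Q]}+O(n_0)\leq\frac{k^{m+1}\bar N^{m+1}}{m!}=\frac{m+1}{4(g-1)}\,k\Omega\Sigma\Pi.$$

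Third, there is a subspace $V'\subseteq V$ of dimension $n_1\geq\Pi/(200g)^m$ all of whose nonzero elements have index at most $m/100$ at $P$. For this write $L=L_{87/100}+\frac3{100}N$. The first summand is ample by Lemma \ref{nef}, so $kL_{87/100}$ has a section not vanishing at $P$. By Riemann-Roch, for each integer $0\leq e_i\leq ka_i^2/100$ the bundle $\frac3{100}ka_i^2\Theta_C$ has a section vanishing to order exactly $e_i$ at $P_i$. Multiplying, we get for each such tuple $e$ an element of $V$ which is $z^e$ times a unit at $P$. Their span is the required $V'$.

Order the basis by increasing height, and let $j_0:=n_0-n_1+1$. By the first two observations, $n_1h(\sigma_{j_0})\leq(m+1)k\Omega\Sigma\Pi$. The span of $\sigma_1,\ldots,\sigma_{j_0}$ meets $V'$ nontrivially, so these sections cannot all have index greater than $m/100$ at $P$. One of them is the required $\sigma$.
\end{proof}

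\subsection*{The product formula.}

Let $\sigma$ be as in Lemma \ref{section}, and let $e$ attain its index at $P$. We claim that
\begin{equation}\label{cauchy}
\log\|\partial^e\sigma(P)\|_v\leq\log\sup\|\sigma\|_v+T_v\sum_ie_i+\begin{cases}k\Sigma+\sum_ie_i&v\mid\infty,\\0&v\nmid\infty.\end{cases}
\end{equation}
On the polydisc $\prod_iD_{P_i}$ write $\sigma=F\tau$, where $\tau$ is a frame, and let $F_e$ be the coefficient of $z^e$ in $F$. By Lemma \ref{discs} the factors $dz_i$ contribute at most $T_v\sum e_i$. So we need only bound $|F_e|_v\cdot\|\tau(P)\|_v$.

Let $v$ be finite. By the N\'eron mapping property, each $\iota_{\mathbf n}$ sends the polydisc into one residue class of the N\'eron model of $J$. The canonical metric of $\Theta$ differs from a model metric by a constant on each component of the special fibre \cite{neron}. This holds for $\overline{K_v}$-points too, because the reduction is semistable. So we may take $\tau$ of constant norm, and \eqref{cauchy} is the ultrametric Cauchy inequality.

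Let $v$ be archimedean. The curvature of $k\bar L$ is at most that of $k\bar N$, which is $\sum2gka_i^2\,\pr_i^*\mu$. So by \eqref{bergman} the function $\Psi:=\log\|\tau\|_v+2k\sum a_i^2\psi(z_i)$ is plurisubharmonic. Choose positive integers $l_i$ proportional to $a_i^{-2}$, and give $z_i$ the weight $l_i$. Let $F_{\min}$ be the part of $F$ of least weight. That weight is $W:=\sum l_ie_i$. For $|\zeta_i|=\frac12$ put $z(t):=(\zeta_it^{l_i})_i$. The function
$$t\mapsto\log|t^{-W}F(z(t))|+\Psi(z(t))$$
is subharmonic on $|t|\leq1$. The maximum principle gives
$$\log|F_{\min}(\zeta)|+\log\|\tau(P)\|_v\leq\log\sup\|\sigma\|_v+k\Sigma\log\tfrac43.$$
Since $|F_e|\leq2^{\sum e_i}\max_\zeta|F_{\min}(\zeta)|$, this proves \eqref{cauchy}.

Finally $\partial^e\sigma(P)\neq0$, so
$$0=kh_{\bar L}(P)+\sum_ie_ih_{\bar\omega}(P_i)+\sum_vw_v\log\|\partial^e\sigma(P)\|_v.$$
The first term is at most $-km/20$, by \eqref{negative}. The bound on the index gives $\sum e_i\leq mk\Sigma$ and, as $a_i|P_i|\leq1$, also $\sum e_i|P_i|^2\leq km/100$. So by \eqref{adjunction} the second term is at most $km/100+mk\Omega\Sigma$. The third is at most $g^{O(m)}k\Omega\Sigma$, by \eqref{cauchy}, \eqref{T}, and Lemma \ref{section}. Therefore
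$$\frac m{25}\leq g^{O(m)}\,\Omega\Sigma\leq g^{O(r)}\cdot\frac{m\,\Omega}{|P_1|^2}.$$
For large $c$ this contradicts $|P_1|^2\geq g^{cr}\Omega$. Theorem \ref{scales} is proved.\qed

\section{Proofs of Theorems \ref{integral} and \ref{rational}.}

The case $M=0$ of the following lemma is the Kabatiansky-Levenshtein bound \cite{kl}, whose proof we adapt.

\begin{lem}\label{codes}
Let $n\geq2$, $r\geq4$, and $0<\eps\leq1$. Let $\uu_1,\ldots,\uu_N\in\R^r$ be unit vectors. Suppose there is a positive semidefinite matrix $M$, with diagonal entries at most $A$, such that
$$\uu_i\cdot\uu_j+M_{ij}\leq a:=\frac{1+\eps/20}{n}\qquad(i\neq j).$$
Then $N\leq(1+A)\cdot n^{O_\eps(1)}\cdot b(n)^{(1+\eps/2)r}$.
\end{lem}

\begin{proof}
Let $p_j(t)$ be the Gegenbauer polynomials of the unit sphere of $\R^r$, orthonormal for its uniform probability measure. Then $p_j(1)>0$, and $p_j(1)^2$ is the dimension of the space of spherical harmonics of degree $j$. Also $tp_j=c_{j+1}p_{j+1}+c_jp_{j-1}$, where for $j\geq1$
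$$4c_j^2=1-\frac{(r-2)(r-4)}{(2j+r-2)(2j+r-4)}\geq\gamma(j/r)^2,\quad\gamma(\rho):=\sqrt{1-(1+2\rho)^{-2}}.$$
Call a polynomial \emph{positive} if it is a nonnegative combination of the $p_j$. By Schoenberg's theorem, positive polynomials are closed under products, and applying one entrywise to $t_{ij}:=\uu_i\cdot\uu_j$ gives a positive semidefinite matrix.

Put $\rho:=(1+\eps/2)\rho_n<0.12$. We have $\gamma(\rho_n)=1/n$, and $d\log\gamma/d\log\rho\geq\frac13$ on $(0,0.12]$. So $\gamma(\rho)\geq(1+\eps/8)/n$. Choose $l=l(\eps)$ with $(1+\eps/8)\cos(\pi/l)\geq1+\eps/10$, and put
$$a':=\frac{1+\eps/10}{n},\qquad F:=\sum_{i=1}^{l-1}\sin(\pi i/l)\,p_{\lceil\rho r\rceil+i}.$$
The recurrence shows that $(t-a')F$ is positive. Hence so is $(t-a')F^2$. The polynomial $F^2-\|F\|^2$ is positive too, since $\|F\|^2$ is the coefficient of $p_0=1$ in $F^2$. Moreover $\sum F(t_{ij})^2M_{ij}\geq0$, as it is the trace of a product of positive semidefinite matrices. Therefore
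$$(a'-a)N^2\|F\|^2\leq\sum_{i,j}F(t_{ij})^2\,(t_{ij}+M_{ij}-a)\leq N(1+A)F(1)^2,$$
where the last step uses that the terms with $i\neq j$ are nonpositive.

Let $k:=\deg F\leq\rho r+l$ and $\kappa(\rho):=(1+\rho)\log(1+\rho)-\rho\log\rho$. By Cauchy-Schwarz,
$$\frac{F(1)^2}{\|F\|^2}\leq\sum_{j\leq k}p_j(1)^2\leq\binom{r+k}{k}\leq\frac{(1+\rho)^{r+k}}{\rho^k}\leq(1+1/\rho)^le^{\kappa(\rho)r}.$$
Now $\rho\gg n^{-2}$. Also $\kappa$ is concave with $\kappa(0)=0$, so $\kappa(\rho)\leq(1+\eps/2)\log b(n)$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rational}]
We may assume that $X$ is finite and $r\geq4$. Put $\delta:=\eps/60$.

Call $P$ \emph{small} if $|P|^2\leq g\beta/4$, and suppose that $X$ has $N$ small points. Apply Lemma \ref{gap} to them, with all $t_v=0$. The positive semidefinite matrix $(\langle P,Q\rangle+M_{PQ})$ has diagonal entries $O_\eps(g^4\Omega)$ and off-diagonal entries at most $-\beta/4$. The sum of its entries is nonnegative, so $N\ll_\eps g^6$.

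Among the points of $X$ of height at least $g^{cr}\Omega$, select a lowest one, then a lowest one whose height is at least $g^{cr}$ times as large, and so on. By Theorem \ref{scales} fewer than $150r$ points are selected. So the heights of all points of $X$ that are not small lie in $O(r)$ intervals of the form $[H,g^{O(r)}H]$. They therefore lie in $O_\eps(r^2\log g)$ intervals
\begin{equation}\label{shell}
[H,(1+\delta)H],\qquad H\geq g\beta/4.
\end{equation}

Apply Lemma \ref{gap}, with all $t_v=0$, to the points whose heights lie in one such interval. We get $\langle P,Q\rangle+M_{PQ}\leq(1+\delta)H/g$ for $P\neq Q$. After division by $|P||Q|\geq H$, this is the hypothesis of Lemma \ref{codes} with $n=g$ and $A\ll_\eps g^5$. So the interval accounts for at most $g^{O_\eps(1)}b(g)^{(1+\eps/2)r}$ points. Since $\log b(n)\gg n^{-2}$, we have
\begin{equation}\label{absorb}
r^2\leq n^{O_\eps(1)}b(n)^{\eps r/2}\qquad(n\geq2),
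\end{equation}
and the first statement follows.

For the second statement, note that $(2g-2)P-\omega\in J(K)$ for $P\in C(K)$. From $\rho_g\leq0.31/g^2$ and $\kappa(\rho)\leq\rho\,(1+\rho/2+\log(1/\rho))$ we get $\log b(g)\leq1.61(\log g)/g^2$. On the other hand $\log(1+2(\log g)/g^2)\geq1.7(\log g)/g^2$. So we may take $\eps=\frac1{20}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{integral}]
Now $K$ is the field in the statement. Let $S'$ consist of $S$, the archimedean places, and the places above $2$, so that $s':=\#S'\leq2s$. For $K$-rational points, the Green's functions of Section \ref{green} take the same value at all places above a given place $v$ of $K$. So we may index both them and the numbers $t_v$ by the places of $K$.

For the first statement we may increase $r$ to at least $4$. Put $\delta:=\eps/60$. By the previous proof and \eqref{absorb}, it suffices to show that at most $O_\eps(1)^sg^{O_\eps(1)}b(2g)^{(1+\eps/2)r}$ integral points $P$ have height in a given interval \eqref{shell}.

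As $f$ is monic, the one or two points at infinity are $K$-rational. Their sum is proportional to $\omega$, so the corresponding vectors add up to zero. Thus each $P$ has $\langle P,Z\rangle\leq0$ for some point $Z$ at infinity. At the cost of a factor $2$ we fix $Z$. At $v\notin S'$ the curve has good reduction and $P$ does not reduce to $Z$, so $G_v(P,Z)=0$. Hence \eqref{mumford} gives
$$\sum_{v\in S'}w_v\max(G_v(P,Z),0)\geq\tau:=\max\left(\frac H{2g}-\beta,\,0\right).$$
If $\tau=0$, put $t_v:=0$ for all $v$. Otherwise let $q:=\lceil s'/\delta\rceil$. Rounding down, we can find for each $P$ integers $(n_v)_{v\in S'}$ with
$$0\leq n_v\leq\frac{q\,w_v}{\tau}\max(G_v(P,Z),0),\qquad\sum_vn_v=q-s'.$$
There are at most $\binom q{s'}\leq O_\eps(1)^s$ such tuples. Fix one, and put $t_v:=n_v\tau/(qw_v)$ for $v\in S'$ and $t_v:=0$ elsewhere.

In either case Lemma \ref{gap} applies to the points in question, with $\sum w_vt_v\geq(1-\delta)\tau$. For $P\neq Q$ it gives
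$$\langle P,Q\rangle+M_{PQ}\leq\frac{(1+\delta)H}{g}-(1-\delta)(\beta+\tau)\leq\frac{(1+3\delta)H}{2g}.$$
Divide by $|P||Q|$ and apply Lemma \ref{codes} with $n=2g$ and $A\ll_\eps g^5$. This proves the first statement.

The second statement needs only a standard $2$-descent. Let $\mathcal O:=\oo_{K,S'}$ and $\mathcal O_f:=\mathcal O[t]/(f)$. The latter is finite \'etale over $\mathcal O$, and so equals $\oo_{K_f,S'}$. The Jacobian $J$ of $C_f$ extends to an abelian scheme over $\mathcal O$, so $2^r\leq\#H^1(\mathcal O,J[2])$. Let $\mathcal M$ be the kernel of the norm $\mathrm{Res}_{\mathcal O_f/\mathcal O}\,\mu_2\to\mu_2$. Then $J[2]$ is $\mathcal M$ for odd $d$ and $\mathcal M/\mu_2$ for even $d$. The long exact sequences give
$$2^r\leq2\cdot\#H^1(\mathcal O_f,\mu_2)\cdot\#H^2(\mathcal O,\mu_2).$$
By the Kummer sequence, Dirichlet's unit theorem, and $\#\mathrm{Br}(\mathcal O)[2]\leq2^{s'}$, these two groups have orders at most $2^{ds'}\#\Cl(\mathcal O_f)[2]$ and $2^{s'}\#\Cl(\mathcal O)[2]$. Enlarging $S$ to $S'$ does not increase the $2$-rank of a class group. Hence
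$$2^r\leq2^{O(ds)}\cdot\#\Cl(\oo_{K,S})[2]\cdot\#\Cl(\oo_{K_f,S})[2].$$
Theorem \ref{rational} says that $\#C_f(K)\leq d^{O(1)}2^{\theta r}$. Since $\theta\ll(\log d)/d^2$, the second statement follows.
\end{proof}

\renewcommand{\refname}{References.}
\begin{thebibliography}{99}

\bibitem{alpoge} L. Alp\"oge, \emph{Note on a theorem of Professor X}, arXiv:2109.14328.

\bibitem{alpoge-genus-two} L. Alp\"oge, \emph{The average number of rational points on genus two curves is bounded}, arXiv:1804.05859.

\bibitem{bombieri-gubler} E. Bombieri and W. Gubler, \emph{Heights in Diophantine geometry}, Cambridge University Press, 2006.

\bibitem{buser} P. Buser, \emph{Geometry and spectra of compact Riemann surfaces}, Birkh\"auser, 1992.

\bibitem{cinkir} Z. Cinkir, \emph{Zhang's conjecture and the effective Bogomolov conjecture over function fields}, Invent. Math. \textbf{183} (2011).

\bibitem{dgh} V. Dimitrov, Z. Gao, and P. Habegger, \emph{Uniformity in Mordell-Lang for curves}, Ann. of Math. \textbf{194} (2021).

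\bibitem{evertse} J.-H. Evertse, \emph{An explicit version of Faltings' product theorem and an improvement of Roth's lemma}, Acta Arith. \textbf{73} (1995).

\bibitem{evertse-silverman} J.-H. Evertse and J. H. Silverman, \emph{Uniform bounds for the number of solutions to $Y^n=f(X)$}, Math. Proc. Cambridge Philos. Soc. \textbf{100} (1986).

\bibitem{faltings} G. Faltings, \emph{Diophantine approximation on abelian varieties}, Ann. of Math. \textbf{133} (1991).

\bibitem{fw} G. Faltings and G. W\"ustholz, \emph{Diophantine approximations on projective spaces}, Invent. Math. \textbf{116} (1994).

\bibitem{habegger} P. Habegger, \emph{Intersecting subvarieties of abelian varieties with algebraic subgroups of complementary dimension}, Invent. Math. \textbf{176} (2009).

\bibitem{hv} H. A. Helfgott and A. Venkatesh, \emph{Integral points on elliptic curves and $3$-torsion in class groups}, J. Amer. Math. Soc. \textbf{19} (2006).

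\bibitem{kl} G. A. Kabatiansky and V. I. Levenshtein, \emph{On bounds for packings on a sphere and in space}, Problemy Peredachi Informatsii \textbf{14} (1978).

\bibitem{kuhne} L. K\"uhne, \emph{Equidistribution in families of abelian varieties and uniformity}, arXiv:2101.10272.

\bibitem{lazarsfeld} R. Lazarsfeld, \emph{Positivity in algebraic geometry I}, Springer, 2004.

\bibitem{lsw} N. Looper, J. Silverman, and R. Wilms, \emph{A uniform quantitative Manin-Mumford theorem for curves over function fields}, arXiv:2101.04593.

\bibitem{mss} A. W. Marcus, D. A. Spielman, and N. Srivastava, \emph{Interlacing families II: mixed characteristic polynomials and the Kadison-Singer problem}, Ann. of Math. \textbf{182} (2015).

\bibitem{mumford} D. Mumford, \emph{A remark on Mordell's conjecture}, Amer. J. Math. \textbf{87} (1965).

\bibitem{neron} A. N\'eron, \emph{Quasi-fonctions et hauteurs sur les vari\'et\'es ab\'eliennes}, Ann. of Math. \textbf{82} (1965).

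\bibitem{salmon} A. Salmon, \emph{The rate of the Delsarte bound for binary codes and spheres}, arXiv:2610.21263.

\bibitem{vojta} P. Vojta, \emph{Siegel's theorem in the compact case}, Ann. of Math. \textbf{133} (1991).

\bibitem{yyz} J. Yu, X. Yuan, and S. Zhou, \emph{Quantitativity on the number of rational points in the Mordell conjecture}, arXiv:2602.01820.

\bibitem{yuan} X. Yuan, \emph{Big line bundles over arithmetic varieties}, Invent. Math. \textbf{173} (2008).

\bibitem{yuan-vojta} X. Yuan, \emph{On Vojta's proof of the Mordell conjecture}, preprint.

\bibitem{zhang-admissible} S. Zhang, \emph{Admissible pairing on a curve}, Invent. Math. \textbf{112} (1993).

\bibitem{zhang-small} S. Zhang, \emph{Small points and adelic metrics}, J. Algebraic Geom. \textbf{4} (1995).

\end{thebibliography}

\end{document}
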